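# Exponential expansions of o-minimal fields

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

After Wilkie [W1] had shown that the real exponential field is o-minimal, the exponential function was adjoined to one o-minimal structure after another ([DMM] and [DS], building on [RE]). This line of work led to the theorem of Speissegger [S], by which every o-minimal expansion of the real field remains o-minimal when exp is added. Here we prove the corresponding theorem over arbitrary real closed fields. We begin by recalling the notions involved.

An **o-minimal field** $K$ is an o-minimal expansion of a real closed field. We use the basic theory in [D1] freely. Unless we say otherwise, "definable" means definable with parameters in the language of $K$, without the logarithms that we are going to add. An **exponential** is an isomorphism $\exp$ from $(K,+,<)$ onto $(K^{>0},\cdot,<)$ with $\exp'=\exp$. By Miller's dichotomy [M], either $K$ defines an exponential, or $K$ is **power bounded**. In the second case every definable function is eventually bounded by a definable power function $x^\lambda$, and the exponents $\lambda$ form a subfield $\Lambda$ of $K$. A structure with an exponential is **exponentially bounded** if each of its definable functions is eventually bounded by an iterate $\exp^n$.

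Can an exponential be added to every o-minimal field without losing o-minimality? One must allow an elementary extension, since a nonarchimedean power series field $\mathbb R((G))$ has no exponential [KKS]. The answer is known to be positive in two cases. If the theory of $K$ has an archimedean model, then it has a model on $\mathbb R$ by [LS], and [S] applies. Foster [F] treated power bounded theories which already define the restricted exponential and in whose prime model $\Lambda$ is cofinal (see also [KA], Section 1).

The general case does not follow by transfer, since there are sentences which hold in some o-minimal field and in no expansion of the real field [HP]. Fornasiero and Servi [FS] proved that Pfaffian closures are o-minimal inside a given definably complete Baire structure, but this does not provide such a structure. As far as we know, the question has been open even for the exponential on $[0,1]$.

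**Theorem 1** *Every o-minimal field $K$ has an elementary extension $K'$ with an exponential such that $(K',\exp)$ is o-minimal. If $K$ is power bounded, then $(K',\exp)$ can be chosen exponentially bounded.*

Thus, in proving a first order statement about all o-minimal fields, one may always assume that an exponential is present.

Following F.-V. and S. Kuhlmann [KK], we work with **logarithms**, that is, not necessarily surjective embeddings $\ell$ of $(K^{>0},\cdot,<)$ in $(K,+,<)$. They obtain exponentials from ascending chains of such logarithms, and they measure growth by the exponential rank. Their fields are power series fields, on which Taylor series supply the logarithm of the 1-units. An arbitrary o-minimal field offers nothing of the kind. Where they have Taylor and growth axioms, we use a **monotonicity axiom**:

**(MA)** $\quad$ *If $f$ and $u_1,\dots,u_k>0$ are continuous definable functions on $[a,b]$, if $c_1,\dots,c_k\in K$, and if $f'+\sum c_iu_i'/u_i\ge0$ outside a finite set, then $f+\sum c_i\,\ell u_i$ is nondecreasing.*

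A logarithm satisfying (MA) will be called **admissible**. It is **unbounded** if its image is cofinal in $K$. The axiom is clearly necessary for o-minimality. Although it only concerns expressions which are linear in $\ell$, it turns out to be sufficient.

**Theorem 2** *Let $\ell$ be an unbounded logarithm on an o-minimal field $K$. Then $\ell$ is admissible if and only if $K$ has an elementary extension $K'$ with an exponential such that $(K',\exp)$ is o-minimal and $\exp^{-1}$ extends $\ell$. If $K$ is power bounded, then $(K',\exp)$ can be chosen exponentially bounded.*

**Theorem 3** *Every o-minimal field has an elementary extension with an unbounded admissible logarithm.*

Theorem 1 is the combination of these two results. We prove Theorem 3 in Sections 2 and 3. The consistency of (MA) comes from a halving argument, which we borrow from the work of Hobby and Rice [HR] and of Stromquist and Woodall [SW] on measures.

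In Section 4 we extend (MA) to nonlinear and implicitly defined functions. The elimination used there is in the spirit of Khovanskii's method, but Rolle's theorem is not available and has to be proved along the way. Section 5 computes the exponential rank of germ fields, adapting an argument of Rosenlicht [R] that also underlies [LMS]. In Section 6 we deduce o-minimality by taking successive limits, as Wilkie [W2] and Gabrielov [G] did over the reals.

## 2 Ascending paths and admissible sets

In this section and the next, $E$, $K$ and $M$ denote small elementary substructures of a large saturated o-minimal field $\mathbb M$. We write $E\langle A\rangle$ for the definable closure of $E\cup A$.

Consider a group $G=(M^{>0})^k\times M^j$, written multiplicatively, and put $n=k+j$. A **path** is a continuous definable map $p:[0,1]\to G$. An **arc** of $p$ is its restriction to an interval $[s,s']$ with $s\le s'$, and the **displacement** of the arc is $p(s')p(s)^{-1}$. Let $D(p)$ be the set of products of the displacements of $n$ arcs of $p$. This set is definable, uniformly in $p$.

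We need the Borsuk–Ulam theorem for o-minimal fields [NKHU]: a continuous definable map from the unit sphere $S^n\subset M^{n+1}$ to $M^n$ takes the same value at some pair of antipodal points.

**Lemma 4** *$D(p)$ is closed under taking square roots in $G$.*

Proof: Given $g\in D(p)$, translate the $n$ arcs and join them into a path $q$ with displacement $g$. For $x\in S^n$, cut $[0,1]$ into consecutive intervals of lengths $x_0^2,\dots,x_n^2$. Let $\Delta(x)\in G\subseteq M^n$ be the product of the displacements of $q$ over the intervals with $x_i>0$. Then $\Delta$ is continuous and $\Delta(x)\Delta(-x)=g$.

Choose $x$ with $\Delta(x)=\Delta(-x)$. The $n$ cuts and the $n-1$ junctions divide $q$ into at most $2n$ translated arcs of $p$. One of the two products involves at most $n$ of them. □

For $c\in M^k$, a path $(\gamma,f)$ in $(M^{>0})^k\times M$ is **$c$-ascending** if $f'+\sum c_i\gamma_i'/\gamma_i\ge0$ outside a finite set. If $(u,b)$ is its displacement, we call $(c,u,b)$ an **ascending triple**. Ascending arcs can be translated and joined, so every element of $D(\gamma,f)$ gives an ascending triple. Running two paths side by side concatenates their tuples $c$ and $u$ and adds their $b$'s. We may also multiply $c$ and $b$ by a positive scalar.

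A set $\Gamma\subseteq M^{>0}\times M$ containing $(1,0)$ is **admissible** if

$$b+\sum c_iy_i\ge0\quad\text{whenever $(c,u,b)$ is ascending and all }(u_i,y_i)\in\Gamma.\tag{1}$$

For each definable family of paths, this is a first order condition on the $u_i$ and $y_i$. So admissibility depends only on the type of $\Gamma$. Moreover, *for fixed $u_i$ it is a convex condition on the $y_i$*.

The triples $(\pm(1,-1),(u,u),0)$ and $(\pm(1,1,-1),(u,v,uv),0)$ are ascending. So are $(-1,u,u-1)$ and $(1,u,1/u-1)$, as one sees by moving monotonically from $1$ to $u$. Hence an admissible set is the graph of a partial homomorphism $\ell$ with

$$1-1/u\le\ell u\le u-1.\tag{2}$$

If its domain is $M^{>0}$, then $\ell$ is an admissible logarithm, and $\ell'(u)=1/u$ by (2). Conversely, the graph of an admissible logarithm is admissible.

**Lemma 5** *The set $\{(1,0)\}$ is admissible.*

Proof: Suppose that $(\gamma,f)$ is $c$-ascending with displacement $(1,-\eta)$, where $\eta>0$. After reparametrizing by the total variation of the coordinates, we may assume that its derivative is bounded. Replace $f(s)$ by $f(s)+\eta s$. Now the path is closed, and $f'+\sum c_i\gamma_i'/\gamma_i\ge\eta$.

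Put $p(s)=(\gamma(s),f(s),s)$. The set of $\delta>0$ with $(1,0,\delta)\in D(p)$ is definable, contains $1$, and is closed under halving by Lemma 4. Hence its infimum is $0$.

For such a $\delta$, let $[s_j,s_j']$ be the corresponding arcs, and put $x_{ij}=\gamma_i(s_j')/\gamma_i(s_j)-1$. In what follows, the implied constants lie in $M$ and do not depend on $\delta$. We have $x_{ij}=O(\delta)$ and $\prod_j(1+x_{ij})=1$, so $\sum_jx_{ij}=O(\delta^2)$. On the $j$-th arc, the definable function $f+\sum_ic_i\gamma_i/\gamma_i(s_j)$ has derivative at least $\eta-O(\delta)$. The increments of $f$ over the arcs add up to $0$. Summing over the arcs therefore gives

$$\eta\delta-O(\delta^2)\le\sum_ic_i\sum_jx_{ij}=O(\delta^2).$$

This is false for small $\delta$. □

**Lemma 6** *Let $\Gamma\subseteq M^{>0}\times M$ be admissible and $a\in M^{>0}$.*

*a) There is $y\in\mathbb M$ such that $\Gamma\cup\{(a,y)\}$ is admissible.*

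*b) If $\Gamma=\{(1,0)\}$, $E\preceq M$, $a>E$ and $y_0\in E$, then we can choose $y\ge y_0$.*

Proof: a) An instance of (1) for the enlarged set reads $\alpha y+\beta\ge0$, where $\alpha$ is the sum of the $c_i$ attached to the new pair. The pairs $(\alpha,\beta)$ coming from paths over $M$ are closed under addition and under positive scalars.

If $\alpha=0$, prolong the path by moving the coordinates attached to the new pair simultaneously from $a$ back to $1$. The result is still ascending, so $\beta\ge0$ because $\Gamma$ is admissible. It follows that each lower bound imposed on $y$ is at most each upper bound. Both kinds occur, by (2). The lower bounds coming from finitely many definable families of paths have a supremum in $M$, and it satisfies all inequalities from these families. Saturation now yields $y$.

b) The same argument works unless some upper bound is less than $y_0$. In that case there is an ascending triple $(c,(a,\dots,a,1,\dots,1),b)$ with $b<y_0$, in which the $c_i$ attached to $a$ have sum $-1$. Since $a>E$, one definable family of paths over $E$ provides such a triple with $x$ in place of $a$, for all large $x\in E$.

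Let $D\subseteq E^2$ be the definable set of all $(x,b)$ such that $(x,\dots,x,1,\dots,1,b)\in D(p)$ for one of these paths $p$. By a) and (2), $b\ge1-1/x$ on $D$. Hence

$$\beta:=\sup_{x_0\ge1}\ \inf\{b\mid(x,b)\in D,\ x\ge x_0\}$$

exists in $E$, and $1\le\beta\le y_0$. By Lemma 4, $D$ is closed under $(x,b)\mapsto(\sqrt x,b/2)$. So $\beta\le\beta/2$, a contradiction. □

## 3 Extending logarithms along chains

We use the following result of [DL]. If $E\preceq M$ and $V$ is the convex hull of $E$ in $M$, then there is $K$ with $E\preceq K\preceq M$ and $K\subseteq V$ which maps isomorphically onto the residue field of $V$. Thus each element of $V$ has a standard part in $K$.

**Lemma 7** *Let $\Gamma$ be a small admissible set whose first coordinates lie in $E$. Then there are $K\succeq E$ in which $E$ is cofinal and an admissible logarithm $\ell$ on $K$ such that $|\ell u-y|<E^{>0}$ for all $(u,y)\in\Gamma$. In particular, $\ell u=y$ if $y\in E$.*

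Proof: Start with some $M_0$ containing $E$ and all coordinates of $\Gamma$. By repeated use of Lemma 6, we obtain a chain $M_0\preceq M_1\preceq\cdots$ and a chain of admissible extensions of $\Gamma$, the $n$-th of which maps $M_n^{>0}$ into $M_{n+1}$. Their union is an admissible logarithm $\ell_\omega$ on $M=\bigcup M_n$.

Choose $K$ as above. For $u\in K^{>0}$, (2) shows that $\ell_\omega u\in V$. Let $\ell u$ be its standard part. The inequalities (1) over $K$ pass to standard parts. □

**Proof of Theorem 3:** Let $E_0$ be the given field and $a_0=1$. Choose $a_{n+1}>E_n$ and put $E_{n+1}=E_n\langle a_{n+1}\rangle$.

Fix $N$. For each $n<N$, Lemma 6 gives an admissible assignment of values to $a_1,\dots,a_N$ in which the value of $a_{n+1}$ is at least $Na_n$. All values are positive by (2). The average of these $N$ assignments is admissible, and it gives $a_{n+1}$ a value $\ge a_n$ for every $n<N$. By saturation, the same can be achieved for all $n$ at once. Now apply Lemma 7 with $E=\bigcup E_n$. □

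The pairs $(K,\ell)$ with $\ell$ admissible and unbounded form a class which is closed under unions of chains. Here an extension is understood to be elementary on the underlying o-minimal fields. So each pair extends to an **existentially closed** one: every finite system of definable conditions and equations $y=\ell u$ which is solvable in an extension within the class is solvable in $K$. **From now on, $(K,\ell)$ is existentially closed.**

A **test** on $K^m$ is a function $f-\ell u$, where $f$ and $u>0$ are definable. The convexity of (1) produces zeros of tests:

**Lemma 8** *Let $w^-,w^+$ be $m$-tuples in an elementary extension of $(K,\ell)$ which lie in the same $K$-definable sets, and assume that $K$ is cofinal in $K\langle w^+\rangle$. Let $g_0,\dots,g_k$ be tests such that $g_0(w^-)g_0(w^+)<0$. For $i\ge1$, assume that $g_i(w^-)$ and $g_i(w^+)$ have the same sign $s_i$, and that they exceed some positive element of $K$ in absolute value if $s_i\ne0$. Then every $K$-definable set containing $w^+$ contains a point of $K^m$ at which $g_0=0$ and $\operatorname{sign}g_i=s_i$ for $i\ge1$.*

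Proof: Write $g_i=f_i-\ell u_i$. Embed the extension in $\mathbb M$ over $K$, and take an automorphism of $\mathbb M$ over $K$ sending $w^-$ to $w^+$. We obtain two admissible extensions of the graph of $\ell$ on $K$ to the elements $u_i(w^+)$. One has the values $\ell u_i(w^+)$, and the other has the images of the values $\ell u_i(w^-)$.

A suitable convex combination $(y_i)$ of the two satisfies $y_0=f_0(w^+)$. For $i\ge1$, the difference $f_i(w^+)-y_i$ has sign $s_i$, and it is not infinitesimal over $K$ unless it is zero. Lemma 7 with $E=K\langle w^+\rangle$ gives an extension within our class in which $w^+$ has the required properties. □

A **gap** $\xi$ is a partition of an ordered field into a nonempty initial segment without maximum and a nonempty final segment without minimum. A statement holds **near $\xi$** if it holds on some interval $[p,q]$ with $p<\xi<q$. A function which is monotone near $\xi$ is bounded near $\xi$. If it is also positive, then it exceeds a positive constant near $\xi$.

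**Corollary 9** *The logarithm $\ell$ is surjective. We denote its inverse by $\exp$.*

Proof: An omitted value $y$ would determine a gap, since $\ell$ is continuous, increasing and unbounded. Realize this gap by $z^-$ and $z^+$ in an elementary extension, with $\ell z^-<y<\ell z^+$. Definable functions are bounded near a gap, so Lemma 8 yields a zero of $y-\ell z$ in $K$. □

## 4 Towers and root maps

We say that a map $F$ **has derivative $L$ on** a set $P\subseteq K^n$ if, for each $a\in P$,

$$F(b)-F(a)=L(a)(b-a)+o(|b-a|)\quad\text{as $b\to a$ within $P$}.$$

The chain rule holds for this notion. A definable map has a definable derivative on each cell of a suitable decomposition.

• **Definition of towers, pieces and root maps.**

We define these notions by simultaneous recursion on the ordinals below $\varepsilon_0$. There are three kinds of **basic maps**, each with an ordinal **weight**:

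1) the map $\operatorname{sg}(a,b)=\operatorname{sign}(a-\ell b)$, with value $0$ for $b\le0$, of weight $1$;
2) the map $\exp$, of weight $\omega+1$;
3) the root maps of height $\mu$, defined below, of weight $\omega^{\mu+1}$.

A **tower** on $K^n$ is a map $w:K^n\to K^m$ obtained from the identity by finitely many steps $w\mapsto(w,R(p(w)))$, with $R$ basic and $p$ definable. Its **height** is the natural (Hessenberg) sum of the weights of the steps. Heights add when towers are combined or substituted into each other.

A **term on $w$** is a definable function of $w$. A **linear function on $w$** is a sum $f+\sum c_i\,\ell u_i$, where $c_i\in K$ and $f$, $u_i>0$ are terms on $w$. A **test on $w$** is a linear function of the form $f-\ell u$.

A term is **$\mu$-simple** if its tower has height $<\omega^{\mu+1}$. A set is $\mu$-simple if its characteristic function is. The $\mu$-simple terms are closed under composition, signs of tests and definition by cases. They include all terms on towers of height $\le\mu$.

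Write $(x,z)$ for the points of $K^n\times K$. Fibres are taken over $x$. A **$\mu$-piece** is a finite intersection of definable cells and of sets $P\cap\{\operatorname{sign}g=s\}$, where $(\tau,g,P)$ is a regular triple of height $<\mu$. A **regular triple** $(\tau,g,P)$ of height $\mu$ consists of a tower $\tau$ of height $\mu$, a test $g$ on $\tau$ and a $\mu$-piece $P$, such that:

a) $\tau$ and $g$ have derivatives on $P$ whose entries are terms on $\tau$;

b) the partial derivative $g_z$ has constant sign on $P$ and is monotone on each fibre.

For such a triple, put

$$V=\{(x,A,B)\mid A<B,\ \ (x,A),(x,B)\in P,\ \ g(x,A)\,g(x,B)<0\}.$$

This set is $\mu$-simple. Choose a tower $\pi$ of height $<\omega^{\mu+1}$ such that $V$ is the preimage under $\pi$ of a definable set. On $V$, let $\phi$ be the unique zero of $g(x,\cdot)$ in $(A,B)$. The **root map** of the triple is $(\pi,\tau(x,\phi))$ on $V$ and $(\pi,0)$ outside $V$. Existence and uniqueness of $\phi$ follow from the case $\rho=\mu$ of the next theorem.

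**Theorem 10** *The following hold for every $\rho$.*

**(P)** *The preimage of a definable set under a tower of height $\rho$ is a finite union of $\rho$-pieces. Each nonempty fibre of a $\rho$-piece is a point or an interval with endpoints in $K\cup\{\pm\infty\}$.*

**(M)** *Let $F$ be a linear function on a tower of height $\rho$ in one variable. If $F$ is continuous on $[a,b]$ and $F'\ge0$ outside a finite set, then $F(a)\le F(b)$.*

**(Z)** *For a regular triple of height $\rho$ and $(x,A,B)\in V$, the function $g(x,\cdot)$ has a zero in $(A,B)$.*

A tower of height $\rho$ only involves root maps of heights less than $\rho$. So the definitions and the proof can proceed together. For the rest of this section we fix $\rho$ and assume the theorem for all smaller ordinals. Note that $\ell x$ is the zero of $z-\ell x$ in $(-1/x,x)$, so $\ell$ is given by a root map of height $0$.

**Lemma 11** *Let $w:K^n\to K^m$ be a tower of height $\le\rho$.*

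*a) The image of $w$ has the form $\{p\in Y\mid\operatorname{sign}g_i(p)=s_i(p),\ 1\le i\le k\}$, where $Y$ and the $s_i$ are definable and the $g_i$ are tests on $K^m$.*

*b) Given finitely many linear functions on $w$, there is a finite definable partition of $K^m$ such that, on the preimage of each part, $w$ and these functions have derivatives whose entries are terms on $w$.*

Proof: We use induction on the height. Only a root step needs comment.

a) The values of a root map are described by the images of $\pi$ and $\tau$, the inequalities $A<z<B$ and the equation $g=0$. Membership in $V$ is a definable condition on the value of $\pi$. A sign requirement can be suspended outside a definable set by putting $f=0$, $u=1$ and $s_i=0$ there.

b) The function $\phi$ is continuous on $V$, because $g$ is continuous on $P$ and strictly monotone on $[A,B]$. For increments within $V$ we get

$$0=g_x\,\Delta x+g_z\,\Delta\phi+o(|\Delta x|+|\Delta\phi|),$$

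where $g_z\ne0$. So $\phi$ has derivative $-g_x/g_z$ on $V$. The chain rule and $\ell'(u)=1/u$ give the rest. □

• **Enclosing a root between simpler functions.**

Let $(\tau,d,P)$ be a regular triple of height $\mu$, with zero $\phi$ on $V$. Let $v$ be a tuple of variables including $x,A,B$. A **bracket** is a pair of $\mu$-simple terms $A^*(v),B^*(v)$ such that, whenever $(x,A,B)\in V$,

$$A^*=\phi=B^*\qquad\text{or}\qquad A\le A^*<\phi<B^*\le B.$$

**Lemma 12** *Let $1\le\mu<\rho$. Given finitely many $\mu$-pieces in the variables $(v,z)$, there is a bracket such that each segment $\{v\}\times[A^*,B^*]$ over $V$ is contained in or disjoint from each of them.*

Proof: We start with $(A,B)$ and shrink it repeatedly. Put $C=\max(|d_z(x,A)|,|d_z(x,B)|)$. By (M), $C$ is a Lipschitz constant for $d(x,\cdot)$ on $[A,B]$.

Given a $\mu$-simple term $r(v)$, we can *exclude* $r$, that is, arrange that each segment is a point or omits $r$. Where $r$ lies in the segment, the signs of $d(x,r)$ and $d(x,B)$ tell us how $r$ compares with $\phi$. If $r=\phi$, replace both ends by $r$. If $r>\phi$, replace $B^*$ by $r-|d(x,r)|/2C$, which lies strictly between $\phi$ and $r$. The case $r<\phi$ is symmetric. The new ends are $\mu$-simple, because $\ell$ is $\mu$-simple for $\mu\ge1$.

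Now use induction on the construction of a piece. For an intersection, treat its members in turn. For a definable cell, exclude the finite endpoints of its fibres. For $P'\cap\{\operatorname{sign}g=s\}$, first treat $P'$. On a segment contained in $P'$, the function $g$ is constant or strictly monotone. Exclude the two current ends, and also the zero of $g$ between them if $g$ changes sign. This zero is given by a root map of height $<\mu$, so it is $\mu$-simple. Afterwards $g$ has constant sign on the segment. □

• **Proof of (P).**

The assertion on fibres follows from (M) and (Z) for smaller heights. For $\rho=0$, the first assertion is cell decomposition. Let $w=(w^-,R(p(w^-)))$ have height $\rho>0$, and let $Y$ be definable. We claim that $w^{-1}(Y)$ is a Boolean combination of sign conditions on tests on towers of height $<\rho$. A definable condition on such a tower is itself a sign condition of this kind.

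For $R=\operatorname{sg}$ the claim is clear. For a root map, let $v$ consist of $w^-$ and the value of $\pi$. This is a tower of height $<\rho$, and only the points mapped into $V$ need attention. For $R=\exp$, let $v=w^-$.

Suppose that $R$ is $\exp$ or a root map of height $0$. Cell decomposition reduces the claim to comparing the exponential or the zero with definable functions of $v$. Each such comparison is decided by signs of tests on $v$.

Suppose that $R$ is a root map of height $\mu\ge1$. The set $\{(v,z)\mid(v,\tau(x,z))\in Y\}$ is a finite union of $\mu$-pieces. By Lemma 12, we may therefore replace $\phi$ by $A^*$. This replaces a step of weight $\omega^{\mu+1}$ by steps of smaller total weight, and the claim is proved.

Finally, let $g$ be a test on a tower $\tau$ of height $\nu<\rho$. Apply Lemma 11 b) to $g$ and then to $g_z$, and subdivide according to the signs of $g_z$ and $g_{zz}$. By (P) and (M) for $\nu$, the whole space is a finite union of $\nu$-pieces $P$ for which $(\tau,g,P)$ is regular. So each set $\{\operatorname{sign}g=s\}$ is a finite union of $\rho$-pieces. The same then holds for Boolean combinations of such sets. □

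• **Proof of (M).**

Let $F$ be a linear function on the tower $w$. By continuity, and by adding $\eta t$ with small $\eta>0$, we may assume that $F'>0$ throughout $[a,b]$. Suppose that $F(b)<F(a)$. The set of $t\in[a,b]$ such that $F\ge F(a)$ on $[a,t]$ has no supremum in $K$, so it determines a gap $\xi$. It suffices to show that $F$ is nondecreasing near $\xi$.

If $F$ is a term on $w$, then (P) already rules out this gap. Hence (M) holds for terms. Together with Lemma 11 and (P), this shows that *every term on $w$ is differentiable and monotone near $\xi$*. By induction, the same holds for every linear function on a tower of smaller height.

If $\rho=0$, we conclude by (MA). Otherwise write $w=(w^-,R(p(w^-)))$. If $R=\operatorname{sg}$, then the last step is constant near $\xi$. If $R=\exp$, then its argument is bounded near $\xi$, and we can replace it by a root map of height $0$ with constant $A$ and $B$. If $R$ is a root map whose argument lies outside $V$ near $\xi$, we can replace it by $\pi$. In each of these cases the height drops.

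There remains the root map of a triple $(\tau,d,P)$ of height $\mu$, with argument in $V$ near $\xi$. Define $v(t)$ as in the proof of (P), and put $S(v,z)=(v,\tau(x,z))$. Then $F(t)=e(v(t),\phi(t))$ for a linear function $e$ on $S$. We write $e(t,z)$ for $e(v(t),z)$, and likewise for other functions. Call $\theta(t)$ **low** if it is a $\mu$-simple function of $v(t)$. For low $\theta$, the entries of $S(t,\theta(t))$ are terms on a tower of height $<\rho$. So we may assume that $\phi$ is not low near $\xi$.

*Step 1: a band around $\phi$.* Near $\xi$, the derivative of $v(t)$ is a definable function of $v(t)$. By Lemma 11 and (P), we can cover the $(v,z)$-space by finitely many $\mu$-pieces on which $S$, $d$ and $e$ have derivatives given by terms on $S$. On each piece, the partial derivatives $d_t,d_z,e_t,e_z$ are then given by terms on $S$. So are

$$\kappa=-e_z/d_z\qquad\text{and}\qquad J=e_t+\kappa\,d_t,$$

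where we put $\kappa=0$ if $d_z=0$. After refining the cover, $\kappa$ and $\kappa_z$ also have such derivatives, and $d_z$, $J$, $\kappa_z$, $\kappa_{zz}$ have constant sign on each piece.

There are low functions $A^*<\phi<B^*$ such that, near $\xi$, the band $A^*(t)\le z\le B^*(t)$ lies in a single piece $Q$ of the cover. For $\mu\ge1$ this follows from Lemma 12. For $\mu=0$ the pieces are definable. Then $(v(t),\phi(t))$ stays in a cell $r_1(v)<z<r_2(v)$ contained in some $Q$ and in $\{A<z<B\}$. The terms $\phi-r_1$ and $r_2-\phi$ on $w$ exceed a constant $\eta>0$ near $\xi$, and we take $A^*=r_1+\eta$ and $B^*=r_2-\eta$.

On the band, $d_z\ne0$. Along each differentiable curve in the band, and for each $c\in K$, we have

$$(e+cd)'=J\,t'+(c-\kappa)\,d'.\tag{3}$$

Taking the graph of $\phi$ gives $F'=J$. Hence $J>0$ on the band.

Put $k(t)=\kappa(t,\phi(t))$ and $b(t)=\kappa(t,B^*(t))$. Restrict $t$ to an interval around $\xi$ on which $A^*$ and $B^*$ are differentiable, and on which $k$, $b$ and $d(t,B^*(t))$ are continuous and monotone. We may replace $d$ by $-d$, then $z$ by $-z$, and then $(t,e)$ by $(-t,-e)$. These replacements let us assume, in turn, that

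$$k\text{ is nondecreasing},\qquad d_z>0,\qquad\kappa_z\ge0.$$

*Step 2: the function $G=e+\kappa d$.* On the graph of $\phi$ we have $G=F$. Consider an arc in the band which is either a vertical segment or the graph of a continuous low function, traversed with increasing $t$. Assume that along the arc $d\ge0$, that $\kappa$ is nondecreasing, and that $d$ is monotone or $\kappa$ is constant. We claim that the final value of $G$ is at least its initial value.

Let $c$ be the final value of $\kappa$ if $d$ is nondecreasing, and its initial value otherwise. By (3), $(e+cd)'\ge0$ outside a finite set. Along the arc, $e+cd$ is a linear function on a tower of height $<\rho$, so it is nondecreasing. Since $d\ge0$, we have $G\le e+cd$ at the start and $G\ge e+cd$ at the end. The claim follows.

*Step 3: a path.* Let $t_1<t_2$ lie in our interval, and put $c=k(t_2)$. For $t\in[t_1,t_2]$ we have $k(t)\le c$. If $b(t)\le c$, put $\theta(t)=B^*(t)$. Otherwise $\kappa_z>0$, and we let $\theta(t)$ be the unique $z\in[\phi(t),B^*(t)]$ with $\kappa(t,z)=c$. It exists by (Z) for the regular triple $(S,\kappa-c,Q)$. The function $\theta$ is continuous.

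It is also low. For $\mu=0$, it is a definable function of $v(t)$. For $\mu\ge1$, apply Lemma 12 to $(S,\kappa-c,Q)$ and to the pieces which make up $\{\kappa=c\}$. The resulting segment lies in one of these pieces, so it is a single point.

Along the graph of $\theta$ we have $\kappa=\min(b,c)$. This is nondecreasing: if $b$ is nonincreasing, then $b\ge b(t_2)\ge k(t_2)=c$. Now go vertically from $(t_1,\phi(t_1))$ to the graph of $\theta$, follow this graph to $t_2$, and go vertically to $(t_2,\phi(t_2))$. The middle part consists of at most two arcs, one with $z=B^*(t)$ and one with $\kappa=c$. On the last segment $\kappa=c$. So Step 2 applies to every arc, and $F(t_1)\le F(t_2)$. □

• **Proof of (Z).**

Fix $(x,A,B)\in V$. By (M), $g(x,\cdot)$ is continuous and strictly monotone on $[A,B]$. If it has no zero, then it changes sign at a gap $\xi$. Realize $\xi$ in an elementary extension by elements $z^-$ and $z^+$ at which $g$ has opposite signs. Put $w^\pm=\tau(x,z^\pm)$.

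By (P), $w^-$ and $w^+$ lie in the same definable sets. By (M), every linear function on $\tau(x,\cdot)$ is monotone near $\xi$. In particular, $K$ is cofinal in $K\langle w^+\rangle$. Take $Y$, $g_i$ and $s_i$ for $\tau$ as in Lemma 11 a). Each $s_i$ is constant near $\xi$, so $g_i$ vanishes or is bounded away from $0$ there.

Now apply Lemma 8. As the definable set, take the part of $Y$ on which $x$ and the $s_i$ have the given values and $A<z<B$. We obtain a point $\tau(x,z)$ with $z\in K$ at which $g=0$. This completes the proof of Theorem 10. □

## 5 The exponential rank of germ fields

From now on we assume that $K$ is power bounded. Expand $K$ by all terms, and let $\mathbb U$ be a sufficiently saturated elementary extension of this expansion. A **closed subfield** is a small substructure of $\mathbb U$. It is closed under $\ell$ and $\exp$, and it is an elementary extension of $K$ in the original language. By (P), every quantifier free formula defines a finite union of pieces, whose fibres are convex in $\mathbb U$.

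**Lemma 13** *For each piece $P$ there are finitely many terms $\theta_j(x,t)$ with the following property. If $E$ is a closed subfield and $a\in E^n$, then $P_a\cap E$ is empty, a point, or an interval with endpoints in $E\cup\{\pm\infty\}$. For each finite endpoint there is $j$ such that it equals $\theta_j(a,t)$ for all large $t\in E$.*

Proof: We use induction on the construction of $P$. Cells and intersections are clear. Let $P=P'\cap\{\operatorname{sign}g=s\}$, and let $\alpha,\beta$ be the endpoints of $P'_a\cap E$. A new endpoint arises only if $g$ takes both signs on $P'_a\cap E$. It is then the zero of $g$, which lies in $E$ because $E$ is closed under the root map. For large $t$, the root map produces it from the arguments $(a,\alpha+1/t,\beta-1/t)$. If $\alpha$ or $\beta$ is infinite, use $-t$ or $t$ instead. □

Consequently, for a quantifier free formula in one variable over $E$ there is a finite set $Z\subset E$ such that

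$$\text{its truth value is constant on every interval $[p,q]$ of $\mathbb U$ with $p,q\in E$ that avoids $Z$.}\tag{4}$$

In the same way, a term over $E$ is differentiable on such intervals and is constant or strictly monotone on them. Its derivative is a term on the same tower.

Call $E$ **complete** if it has no gap whose two sides come arbitrarily close to each other.

**Lemma 14** *Every closed subfield is dense in a complete closed subfield.*

Proof: By Zorn's lemma, take a maximal closed subfield $E$ in which the given one is dense. Suppose that $b\in\mathbb U$ realizes a gap of $E$ whose sides come arbitrarily close. Each term $\theta$ over $E$ has bounded derivative near this gap. So $\theta(b)$ can be approximated by elements of $E$ to within any positive element of $E$. Hence $E$ is cofinal and dense in the closed subfield generated by $E$ and $b$. This contradicts maximality. □

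For a closed subfield $E$, choose $t\in\mathbb U$ satisfying exactly those quantifier free formulas over $E$ which hold for all large elements of $E$. The closed subfield $E[t]$ generated by $E$ and $t$ is the field of germs at $+\infty$ of terms over $E$. In the language of [KK], part a) of the next theorem says that passing to $E[t]$ puts exactly one new element on top of the principal exponential rank of $E$.

We use the Wilkie inequality of [D2] in the following form. If $H=E\langle a_1,\dots,a_k\rangle$ is valued by the convex hull of $E$, then its value group is an ordered $\Lambda$-vector space of dimension at most $k$.

**Theorem 15** *a) If $h\in E[t]$ and $h>E$, then $\ell^nt\le h\le\exp^nt$ for some $n$.*

*b) If $E$ is complete, then every element of $E[t]$ which is bounded by $E$ has a standard part in $E$.*

Proof: The element in question lies in $H=E\langle w(t)\rangle$ for some tower $w$ with parameters from $E$. The field $H$ contains $t$ and is closed under differentiation. Its value group has finitely many $\Lambda$-archimedean classes. Choose $m\in H$ with $m>E$ whose value lies in the smallest nonzero class. Then every $h\in H$ with $h>E$ satisfies $h\ge m^\lambda\ge\ell m$ for some positive $\lambda\in\Lambda$. Note that $\ell m>E$, since $E$ is closed under $\exp$. We write $h^\dagger=h'/h$. All statements on monotonicity below hold eventually.

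a) We show by induction on the class of $h$ that $h\le\exp^nm$ for some $n$. Put $h_1=h^\dagger/m^\dagger>0$. If $h_1\le C$ for some $C\in E$, then $C\,\ell m-\ell h$ is nondecreasing, so $h\le\exp m$.

Otherwise $h_1>E$. We have $h_1<h^\lambda$ for all positive $\lambda\in\Lambda$, for else the unbounded germ $h^{-\lambda}/\lambda+\ell m$ would be nonincreasing. So $h_1$ has a smaller class than $h$, and $h_1\le\exp^nm$ for some $n$. The derivative of $h_1\,\ell m-\ell h$ is $h_1'\,\ell m\ge0$. Hence $\ell h\le h_1\,\ell m+C$ for some $C\in E$, and $h\le\exp^{n+2}m$.

The bounds in terms of $m$ also apply to $t$, and a) follows.

b) Let $\theta\in H$ be bounded by $E$. We may assume that it is nondecreasing. If $\theta'/m^\dagger\ge\eta$ for some positive $\eta\in E$, then $\theta-\eta\,\ell m$ is nondecreasing, which is impossible. So $\theta'/m^\dagger\le m^{-\lambda}$ for some positive $\lambda\in\Lambda$, and $\theta+m^{-\lambda}/\lambda$ is nonincreasing. The intervals $[\theta,\theta+m^{-\lambda}/\lambda]$ are therefore nested, and their lengths tend to $0$. By completeness, $\theta$ has a limit in $E$. □

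## 6 Eliminating quantifiers by successive limits

• **Construction of the chain.**

By Lemma 14, choose a complete closed subfield $K_0\supseteq K$. Given $K_i$, form the germ field $K_i[t_{i+1}]$. Let $K_{i+1}$ be a complete closed subfield in which it is dense. Put $K_\omega=\bigcup K_i$.

**Lemma 16** *a) A quantifier free formula over $K_i$ which holds on an open interval of $K_i$ holds on the same interval of $K_\omega$.*

*b) For each $y\in K_\omega$ there is $n$ such that either $|y|\ge\ell^nt_1$, or $|y-L|\le1/\ell^nt_1$ for some $L\in K_0$. In the second case we write $L=\operatorname{st}y$.*

*c) For a quantifier free formula $\psi$ over $K_0$, the truth value of $\psi(t_{s+1},\dots,t_{s+r})$ does not depend on $s\ge0$.*

Proof: a) The assertion passes to $K_i[t_{i+1}]$ by the choice of $t_{i+1}$. It passes from there to $K_{i+1}$ by density and (4). Now iterate.

b) By Theorem 15 b) and density, every element of $K_{i+1}$ bounded by $K_i$ has a standard part in $K_i$. So either $|y|>K_1$, or $y$ lies within $1/t_1$ of some $y_1\in K_0[t_1]$. If $|y_1|>K_0$, apply Theorem 15 a) to $|y_1|$. Otherwise $y_1$ has a standard part $L\in K_0$. If $y_1\ne L$, apply Theorem 15 a) to $1/|y_1-L|$.

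c) For $r=1$ this follows from a). Let $r>1$. The formula holds if and only if it holds with $t_{s+r}$ replaced by all large elements of $K_{s+r-1}$. By Theorem 15 a), this means that

$$\psi(t_{s+1},\dots,t_{s+r-1},\exp^nt_{s+r-1})$$

holds for all large $n$. By induction on $r$, none of these statements depends on $s$. □

• **The definable sets of $K_0$.**

**Theorem 17** *For each formula $\varphi(x)$ in the language of $\mathbb U$ there is a quantifier free formula $\psi$ such that, for all $s\ge0$ and $a\in K_s^n$,*

$$K_s\models\varphi(a)\iff\psi(a,t_{s+1},\dots,t_{s+r}).$$

Proof: Only the existential quantifier needs an argument. We treat $s=0$. The formula that we construct also works for every other $s$, since the chain starting at $K_s$ has the same properties.

Let $\psi(x,z,\bar t)$ be quantifier free, where $\bar t=(t_1,\dots,t_r)$. For $a\in K_0^n$, put $X_a=\{z\in K_r\mid\psi(a,z,\bar t)\}$. We must express that $X_a\cap K_0\ne\emptyset$. By Lemma 13, the boundary points of $X_a$ are among finitely many elements

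$$\beta_j=\theta_j(a,\bar t,t_{r+1}),$$

where the terms $\theta_j$ depend only on $\psi$. If $X_a\cap K_0$ is nonempty, then it contains the standard part of one of the elements $0$, $\beta_j$, $\beta_j\pm1$, $(\beta_j+\beta_k)/2$. So it suffices to express, for a given term $\eta$, that

$$L=\operatorname{st}\eta(a,t_1,\dots,t_{r+1})\ \text{ exists and lies in }X_a.$$

Put $\eta^*=\eta(a,t_{r+2},\dots,t_{2r+2})$. We use parts b) and c) of Lemma 16, and the fact that $\ell^nt_{r+2}>K_{r+1}$ for all $n$. If $L$ does not exist, they give $|\eta^*|>K_{r+1}$. If $L$ exists, they give $|\eta^*-L|<1/t_{r+1}$. Thus $L$ exists if and only if $|\eta^*|<t_1$.

Assume that $L$ exists. A term is eventually constant or strictly monotone. So $\beta_j\in K_r$ if and only if $\beta_j=\theta_j(a,\bar t,2t_{r+1})$. Consequently,

$$\beta_j=L\iff\beta_j=\theta_j(a,\bar t,2t_{r+1})\ \wedge\ |\beta_j-\eta^*|<1/t_{r+1}.$$

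If this holds for some $j$, then $L\in X_a$ is equivalent to $\psi(a,\beta_j,\bar t)$. If it holds for no $j$, then $L$ is not a boundary point of $X_a$. In that case Lemma 16 a) shows that $L\in X_a$ is equivalent to $\psi(a,\eta^*,\bar t)$. All of these conditions are quantifier free in $a,t_1,\dots,t_{2r+2}$. □

**Proof of Theorem 2:** If the extension exists, then (MA) follows from the mean value theorem in $(K',\exp)$.

Conversely, let $\ell$ be admissible. If $K$ already defines an exponential, with inverse $\log$, then (MA) applied to $\pm(\log-\ell)$ gives $\ell=\log$, and we take $K'=K$. Otherwise $K$ is power bounded. We extend $(K,\ell)$ to an existentially closed pair, construct the above chain, and take $K'=K_0$.

By Theorem 17, each subset of $K_0$ definable in $(K_0,\exp)$ is the trace of a quantifier free definable subset of some $K_r$. By Lemma 13, the latter is a finite union of points and intervals. By Lemma 16 b), each of its endpoints is infinite over $K_0$ or has a standard part in $K_0$. So the trace is a finite union of points and intervals of $K_0$. Hence $(K_0,\exp)$ is o-minimal.

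Finally, Theorem 17 and Lemma 16 c) show that $(K_0,\exp)\preceq(K_1,\exp)$. If $f$ is definable in $(K_0,\exp)$, then $|f(t_1)|\le\exp^nt_1$ for some $n$, by Theorem 15 a). Since $t_1>K_0$, o-minimality gives $|f(x)|\le\exp^nx$ for all large $x\in K_0$. This proves Theorem 2, and with it Theorem 1. □
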